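\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{ytableau}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\def\qed{\hfill \rule{4pt}{7pt}}
\def\pf{\noindent {\it Proof.} \hskip 2pt}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\rad}{rad}

\begin{document}
\begin{center}
{\large\bf On the Average Size of Core Partitions with Many Moduli\\ and the Localization of Lipschitz Surfaces}
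\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Johnson proved Armstrong's formula for the average size of an $(a,b)$-core partition. In this paper, we determine up to a constant factor the average size of an $(a,b_1,\ldots,b_k)$-core for every $k\geq 2$, provided that the $b_j$ are comparable, exceed a constant times $a(\log a)^4$, and satisfy no short linear relation modulo $a$. With four or more moduli, the average size has order $b_1^2$ for almost all such tuples. We deduce this from matching upper and lower bounds for the variance of a random height function with hard constraints. The same bounds show that a uniformly random real Lipschitz function on a discrete torus of dimension at least three has bounded variance, which is the periodic form of a question of Brascamp, Lieb and Lebowitz.
\end{abstract}

\noindent {\bf Keywords}: core partition, average size, height function, log-concavity, effective resistance

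\noindent {\bf AMS Subject Classifications}: 05A17, 05A16, 60C05, 82B41

\section{Introduction}

The aim of this paper is to find the order of the average size of a simultaneous core partition when the number of moduli is arbitrary.

Let $\lambda=(\lambda_1,\lambda_2,\ldots)$ be a partition, padded with zeros, and let $|\lambda|=\sum\lambda_i$ be its size. The hook length of a box in its Young diagram counts the box together with the boxes to its right in the same row and below it in the same column. We call $\lambda$ a $t$-core if no hook length is divisible by $t$, and a $(t_1,\ldots,t_r)$-core if it is a $t_i$-core for every $i$. The numbers $t_i$ are the moduli. For example, Figure \ref{fig} shows a $(3,5)$-core of size $8$. There are finitely many $(t_1,\ldots,t_r)$-cores when $\gcd(t_1,\ldots,t_r)=1$.

\begin{figure}[h]
\begin{center}
\begin{ytableau}
7&4&2&1\\ 4&1\\ 2\\ 1
\end{ytableau}
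\end{center}
\caption{The hook lengths of $\lambda=(4,2,1,1)$.}\label{fig}
\end{figure}

For coprime $a$ and $b$, Anderson \cite{And} counted the $(a,b)$-cores, and Olsson and Stanton \cite{OS} found the largest one. Armstrong \cite{AHJ} conjectured that their average size is
\begin{equation}\label{arm}
(a-1)(b-1)(a+b+1)/24.
\end{equation}
Stanley and Zanello \cite{SZ} proved this for $b=a+1$, and Johnson \cite{Joh} and Wang \cite{Wang} proved it in general. Even-Zohar \cite{EZ} obtained the limit law of the size.

Yang, Zhong and Zhou \cite{YZZ} determined the number, the maximum size and the average size of $(s,s+1,s+2)$-cores. Other special families, such as arithmetic progressions, were treated in \cite{AL,BNY,NS,Wang}. For general moduli, the cores are the lattice points of a polytope \cite{CHK,Joh}. The dimension of this polytope grows with the smallest modulus. To our knowledge, not even the order of the average size has been found for general tuples of four or more moduli. We prove the following counterpart of \eqref{arm}.

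\begin{thm}\label{thm1}
For $k\geq2$ and $\kappa\geq1$ there is a constant $C_0$ with the following property. Let $a\geq2$ and $B\geq C_0a(\log a)^4$. Let $b_1,\ldots,b_k\in[B,\kappa B]$ be integers with $\gcd(a,b_1,\ldots,b_k)=1$. Assume that no nonzero $c\in\ZZ^k$ with $|c|_\infty<C_0\log a$ satisfies $\sum c_jb_j\equiv0\pmod a$. Then the average size of an $(a,b_1,\ldots,b_k)$-core lies between $C_0^{-1}$ and $C_0$ times
\begin{equation}\label{main}
\frac{B^2}{a}\sum_{t=1}^{a-1}\frac{1}{\sin^2(\pi tb_1/a)+\cdots+\sin^2(\pi tb_k/a)}.
\end{equation}
The same bounds hold if, for any set of indices $j$, we add a modulus $b_j'\in[B,\kappa B]$ with $b_j'\equiv-b_j\pmod a$.
\end{thm}

For $k=1$, the expression \eqref{main} equals $B^2(a^2-1)/(3a)$, which has the same order $aB^2$ as \eqref{arm}. With four or more moduli, the dependence on $a$ disappears.

\begin{thm}\label{thm2}
For $k\geq3$ there is a constant $C_1$ with the following property. Let $a\to\infty$ and $B\geq C_1a(\log a)^4$. Among the integer tuples $(b_1,\ldots,b_k)\in[B,2B]^k$ with $\gcd(a,b_1,\ldots,b_k)=1$, a proportion $1-o(1)$ are such that the average size of an $(a,b_1,\ldots,b_k)$-core lies between $B^2/C_1$ and $C_1B^2$.
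\end{thm}

We shall see that a random core is a random surface over a $k$-dimensional torus, and that Theorem \ref{thm2} says that this surface is localized. The surface is subject only to hard constraints. The basic model of this kind is the uniformly random real Lipschitz function, or hammock model, whose fluctuations were asked about by Brascamp, Lieb and Lebowitz \cite{BLL}. Mi\l o\'s and Peled \cite{MiP} proved a logarithmic lower bound in dimension two. Upper bounds for various degenerate potentials were given by Magazinov and Peled \cite{MaP}, Dario \cite{Dar} and Sellke \cite{Sel}, under hypotheses that exclude the hammock model. Peled \cite{Pel} proved localization for integer valued Lipschitz functions in sufficiently high dimension. Our proof also gives the following result, whose upper bound we have not seen proved before.

\begin{thm}\label{thm3}
Let $k\geq2$ and $m\geq3$. Choose $u\colon(\ZZ/m\ZZ)^k\to\RR$ uniformly among the functions with $u_0=0$ and $|u_x-u_y|\leq1$ for all neighbors $x,y$. For $x\neq0$, up to factors depending only on $k$, the variance of $u_x$ is $\log(1+\mathrm{dist}(0,x))$ if $k=2$, and is $1$ if $k\geq3$.
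\end{thm}

The proof has three steps. First, a discrete Brunn--Minkowski inequality, averaged over the translations of the torus, gives joint tail bounds for the slack in the constraints. These take the place of reflection positivity, which is not available for cores. Next, we add Gaussian noise to the surface. Up to a very small error, the result has a log-concave density, and the Hessian of its negative logarithm is the Laplacian of an electrical network. Finally, we show that the edges of large conductance percolate. This yields a bound on the variance by the method of Magazinov and Peled \cite{MaP}.

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

In this section, we state a variance estimate for height functions on a torus and derive the three theorems from it.

Fix $k\geq2$ and $\kappa\geq1$. Let $\Lambda\subseteq\ZZ^k$ be a subgroup of finite index $n\geq2$, let $V=\ZZ^k/\Lambda$, and let
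\[g=\min\{|c|_\infty : c\in\Lambda,\ c\neq0\}.\]
Let $G$ be the graph on $V$ with edges $\{x,x+\be_j\}$, where $\be_1,\ldots,\be_k$ is the standard basis. Let $R(x,y)$ be the effective resistance in $G$, so that $1/(2k)\leq R(x,y)\leq n$ for $x\neq y$. We refer to \cite{LP} for electrical networks. Unless stated otherwise, distances are measured with $|\cdot|_\infty$.

Choose a set $D$ with $\{\be_1,\ldots,\be_k\}\subseteq D\subseteq\{\pm\be_1,\ldots,\pm\be_k\}$. Let $E$ be the set of directed edges $(x,x+s)$ with $x\in V$ and $s\in D$. We call $s$ the type of the edge. For $h\in\ZZ^E$ and $z\in\RR^V$, the \emph{gap} of $z$ at $e=(x,y)$ is
\[\eta_e=\eta_e(z)=h_e+z_x-z_y.\]
Let $\cZ(h)$ be the set of $z\in\ZZ^V$ whose gaps are all nonnegative. Its elements are called height functions. Let $N(h)$ be their number modulo additive constants. It is finite, since the gaps determine $z$ up to a constant and have sum $\sum h_e$. A random height function is a uniformly chosen class.

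Let $M$ be a positive integer. We call $h$ \emph{homogeneous of scale $M$} if $M\leq h_e\leq\kappa M$ for all $e$, and there are real numbers $\mu_s$ and $\alpha_x$ such that $h_e=\mu_s+\alpha_x-\alpha_y$ for each edge $e=(x,y)$ of type $s$. In this case, for every $v\in V$, we have $h_{e+v}-h_e=\beta_x-\beta_y$ for some $\beta\in\ZZ^V$, and $\beta$ can be absorbed into $z$. Hence $N(h+t)$ does not change when $t\in\ZZ^E$ is translated, and the law of the gaps is translation invariant. In particular, $\EE\eta_e\leq\kappa M$.

\begin{thm}\label{var}
There is a constant $C_2=C_2(k,\kappa)$ with the following property. If $h$ is homogeneous of scale $M\geq C_2(\log n)^4$ and $g\geq C_2\log n$, then for all $x,y\in V$,
\[C_2^{-1}M^2R(x,y)\leq\Var(z_x-z_y)\leq C_2M^2R(x,y).\]
\end{thm}

Below, $c$ and $C$ denote positive constants that depend only on $k$ and $\kappa$ and may change from line to line.

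To pass to cores, put $\Delta(\lambda)=\{i-1-\lambda_i: i\geq1\}$. This is a reflected and extended form of the $\beta$-set. We use the following standard facts, see \cite{GKS,Joh,Wang}. The translates of the sets $\Delta(\lambda)$ run exactly once through the subsets of $\ZZ$ that are bounded below and contain all large integers. The partition $\lambda$ is a $t$-core if and only if $\Delta(\lambda)+t\subseteq\Delta(\lambda)$. If $\lambda$ is an $a$-core and $w_x$ is the least element of $\Delta(\lambda)$ congruent to $x$ modulo $a$, then
\begin{equation}\label{size}
|\lambda|=\frac{1}{4a^2}\sum_{x,y\in\ZZ/a\ZZ}(w_x-w_y)^2-\frac{a^2-1}{24}.
\end{equation}
For example, the partition in Figure \ref{fig} with $a=3$ has $(w_0,w_1,w_2)=(6,1,-4)$, and \eqref{size} gives $300/36-1/3=8$.

\medskip
\noindent{\it Proof of Theorem \ref{thm1}.}
Let $\Lambda$ be the kernel of $c\mapsto\sum c_jb_j\bmod a$. Then $V=\ZZ/a\ZZ$, which we represent by $0,\ldots,a-1$. Let $D$ contain $-\be_j$ when the modulus $b_j'$ is present. For a modulus $b$ and the corresponding edge $e=(x,x+b)$, put $h_e=\lfloor(x+b)/a\rfloor$. Then $h$ is homogeneous of scale $M=\lfloor B/a\rfloor$, with $\mu_s=b/a$, with $\alpha_x=x/a$, and with $2\kappa+1$ in place of $\kappa$.

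An $a$-core is a $b$-core if and only if $w_{x+b}\leq w_x+b$ for all $x$. Writing $w_x=x+az_x$, we see that the translates of the sets $\Delta(\lambda)$ of our cores correspond to the elements of $\cZ(h)$. Adding $1$ to $z$ translates the set by $a$. So every core corresponds to exactly $a$ classes of height functions. Translating the set by $1$ shows that $\EE(w_{x+1}-w_x)$ does not depend on $x$, so it is zero. By \eqref{size},
\[\EE|\lambda|=\frac14\sum_{x,y}\Var(z_x-z_y)-\frac{a^2-1}{24}.\]
We apply Theorem \ref{var}. Each variance with $x\neq y$ is at least $cM^2$, so the last term can be absorbed when $C_0$ is large. Finally, $\sum_{x,y}R(x,y)$ is $2a$ times the sum of the reciprocals of the nonzero Laplacian eigenvalues of $G$. These eigenvalues are $4\sum_j\sin^2(\pi tb_j/a)$ for $1\leq t\leq a-1$. This gives \eqref{main}.
\qed

\medskip
\noindent{\it Proof of Theorem \ref{thm2}.}
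Since $B/a\to\infty$, we may treat the residues of the $b_j$ as independent and uniform. The gcd condition has probability at least $1/\zeta(3)$. Put $g_0=\lceil C_0\log a\rceil$. The probability of a nonzero relation with $|c|_\infty<g_0$ is at most $(2g_0)^kg_0/a=o(1)$. The sum in \eqref{main} is at least $(a-1)/k$, so it remains to bound it by $Ca$ with probability $1-o(1)$.

Let $\theta_t=\max_j\|tb_j/a\|$, where $\|\cdot\|$ is the distance to $\ZZ$. The $t$th term is at most $\theta_t^{-2}$. Let $F_r(\theta)=\sum_{|i|<r}(1-|i|/r)\cos(2\pi i\theta)$ be the Fej\'er kernel. It is nonnegative, and is at least $4r/\pi^2$ for $\|\theta\|\leq1/(2r)$. In the absence of short relations, we have $\sum_{t=0}^{a-1}\prod_jF_r(tb_j/a)=a$ for $r\leq g_0$. So at most $Car^{-k}$ values of $t$ have $\theta_t\leq1/(2r)$. Summing over $r=1,2,4,\ldots$, we find that the terms with $\theta_t>1/(2g_0)$ contribute at most $Ca$, because $k\geq3$.

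If $t$ has order $d$ in $\ZZ/a\ZZ$, then $(tb_j/a)_j$ is uniform on $(d^{-1}\ZZ/\ZZ)^k$. Hence
\[\EE\big[\theta_t^{-2};\,0<\theta_t\leq1/(2g_0)\big]\leq d^{2-k}\sum_{0<|c|_\infty\leq d/(2g_0)}|c|_\infty^{-2}\leq Cg_0^{2-k}.\]
By Markov's inequality, the remaining terms contribute at most $a$ with probability $1-o(1)$.
\qed

\medskip
\noindent{\it Proof of Theorem \ref{thm3}.}
We may assume that $m$ is large. Take $\Lambda=m\ZZ^k$, $D=\{\pm\be_1,\ldots,\pm\be_k\}$ and $h_e=M$. As $M\to\infty$, the bounded random vector $(z-z_0\one)/M$ converges in law to $u$. By Theorem \ref{var}, $\Var u_x$ is comparable to $R(0,x)$, which is well known to have the stated order.
\qed

\medskip
From now on, we assume the hypotheses of Theorem \ref{var} with $C_2$ sufficiently large. In particular, $M$ and $g$ exceed any constant that arises. The proof of Theorem \ref{var} rests on two results. The first one controls small and large gaps. For $t\in\ZZ_{\geq0}^E$, write $|t|=\sum t_e$.

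\begin{thm}\label{gaps}
There is $\varepsilon=\varepsilon(k,\kappa)\in(0,1)$ such that the following hold.
\begin{itemize}
\item[\rm(a)] If $x_1,y_1,\ldots,x_r,y_r$ are distinct vertices and $I_1,\ldots,I_r$ are sets of at most $\rho$ integers, then $\PP(z_{y_i}-z_{x_i}\in I_i\text{ for all }i)\leq(C\rho/M)^r$.
\item[\rm(b)] For every $S\subseteq E$, we have $\PP\big(\sum_{e\in S}\eta_e\leq\varepsilon M|S|\big)\leq(100k)^{-2|S|}$.
\item[\rm(c)] For every $t\in\ZZ_{\geq0}^E$, we have $\PP(\eta_e\geq t_e\text{ for all }e)\leq\exp(-c|t|/M)$.
\end{itemize}
\end{thm}

The second result concerns $Y=z+\sigma\cN$, where $\cN$ is an independent standard Gaussian vector in $\RR^V$. Such pairs $(z,Y)$ are taken modulo the addition of the same integer constant to both. Then $Y$ has density proportional to
\[f_\sigma(\varphi)=\sum_{z\in\cZ(h)}\exp\big(-|\varphi-z|^2/2\sigma^2\big)\]
on $\RR^V/\ZZ\one$, where $|\cdot|$ is the Euclidean norm. Given $Y=\varphi$, the law $\PP_\varphi$ of $z$ on $\cZ(h)$ is proportional to the summand. Let $\Cov_\varphi$ denote covariance under $\PP_\varphi$. Put $\omega_{xy}(\varphi)=\sigma^{-4}\Cov_\varphi(z_x,z_y)$, and define the symmetric matrix $\cL(\varphi)$ by
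\[\langle v,\cL(\varphi)v\rangle=\sum_{\{x,y\}\subseteq V}\omega_{xy}(\varphi)(v_x-v_y)^2.\]
We call a quantity \emph{negligible} if it is $O(\exp(-cM^{1/4}))$. Since $M\geq C_2(\log n)^4$ with $C_2$ large, a negligible quantity remains so after multiplication by a fixed power of $nM$. Let $\Pi$ be the orthogonal projection onto $\one^\perp$.

\begin{thm}\label{convex}
Let $M^{1/2}\leq\sigma\leq M$. There are a negligible $\nu>0$ and a smooth function $\Phi$ on $\RR^V$, invariant under adding constants, with the following properties.
\begin{itemize}
\item[\rm(a)] The function $\exp(-\Phi)$ is a probability density on $\one^\perp$. Its fourth moment is at most $(nM)^C$, and its total variation distance from the law of $\Pi Y$ is negligible.
\item[\rm(b)] Everywhere, $\nu\Pi\leq\Hess\Phi\leq I$.
\item[\rm(c)] Outside an event of negligible probability, $\cL(Y)\leq\Hess\Phi(Y)\leq\cL(Y)+2\nu I$.
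\end{itemize}
\end{thm}

\section{Proof of Theorem \ref{gaps}}

In this section, we show that $N(h)$ is log-concave in $h$, and we combine this fact with translation invariance.

The first lemma rests on a discrete Pr\'ekopa--Leindler inequality. For two functions, this inequality is due to Klartag and Lehec \cite{KL}, see also \cite{HKS}. We extend the entropy proof of Gozlan, Roberto, Samson and Tetali \cite{GRST} to any number of functions.

\begin{lem}\label{BM}
If $h,h^1,\ldots,h^q\in\ZZ^E$ and $h^1+\cdots+h^q\leq qh$, then $\prod_iN(h^i)\leq N(h)^q$.
\end{lem}

\pf
We claim that if $f_i,g_i\colon\ZZ^d\to[0,\infty)$ have finite support and
\begin{equation}\label{PL}
\prod_{i=1}^qf_i(z^i)\leq\prod_{i=1}^qg_i\left(\left\lfloor\frac{z^1+\cdots+z^q+(i-1)\one}{q}\right\rfloor\right)
\end{equation}
for all $z^1,\ldots,z^q$, then $\prod_i\sum f_i\leq\prod_i\sum g_i$. The lemma follows by taking $f_i$ and $g_i$ to be the indicators of the elements of $\cZ(h^i)$ and $\cZ(h)$ that vanish at $0$. Indeed, $S_y-S_x\leq qh_e$ implies $\lfloor(S_y+j)/q\rfloor-\lfloor(S_x+j)/q\rfloor\leq h_e$.

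By summing over one coordinate at a time, it suffices to prove the claim for $d=1$. We may assume that no $f_i$ vanishes identically, and that all are supported in $[-A,A]$. Let $X_i$ have law proportional to $f_i$. Couple these variables by writing $X_i$ as $-A$ plus the number of the $2A$ thresholds $\PP(X_i\leq t)$, $-A\leq t<A$, that lie below a common uniform variable in $[0,1]$. Put $X_i'=\lfloor(X_1+\cdots+X_q+i-1)/q\rfloor$.

List all the thresholds as $r_1\leq\cdots\leq r_{2Aq}$, and set $r_j=0$ for $j\leq0$ and $r_j=1$ for $j>2Aq$. The thresholds of $X_i'$ are the $r_j$ with $q\mid j+i-1$. With $\psi(x)=-x\log x$, the entropies therefore satisfy
\[\sum_iH(X_i')=\sum_{j=1-q}^{2Aq}\psi(r_{j+q}-r_j).\]
The sum $\sum_iH(X_i)$ is likewise a sum of terms $\psi(r-l)$ over intervals $[l,r]$. These intervals have the same multiset of left endpoints and the same multiset of right endpoints as above. If $l\leq l'\leq r'\leq r$, then concavity gives
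\[\psi(r-l)+\psi(r'-l')\leq\psi(r'-l)+\psi(r-l').\]
So the sum is largest when the endpoints are matched in increasing order, that is, $\sum H(X_i)\leq\sum H(X_i')$. By \eqref{PL} and Jensen's inequality,
\[\sum_i\log\sum f_i=\sum_i\big(H(X_i)+\EE\log f_i(X_i)\big)\leq\sum_i\big(H(X_i')+\EE\log g_i(X_i')\big)\leq\sum_i\log\sum g_i.\]
This proves the claim.
\qed

\begin{lem}\label{relax}
For $t\in\ZZ_{\geq0}^E$, we have $N(h+t)\leq\exp(C|t|/M)N(h)$.
\end{lem}

\pf
Put $M'=\lfloor M/2\rfloor$. Apply Lemma \ref{BM} to $M'$ copies of $h+t'$ for each of the $n$ translates $t'$ of $t$, together with $|t|$ copies of $h-M'\one$. This gives
\[\left(\frac{N(h+t)}{N(h)}\right)^{M'n}\leq\left(\frac{N(h)}{N(h-M'\one)}\right)^{|t|}.\]
Every function with values in $\{0,\ldots,M'\}$ lies in $\cZ(h-M'\one)$, so $N(h-M'\one)\geq(M/2)^{n-1}$. A class in $\cZ(h)$ is determined by its $n-1$ gaps on a spanning tree, and these have sum at most $2k\kappa nM$. So $N(h)\leq(CM)^{n-1}$, and the lemma follows.
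\qed

\medskip
\noindent{\it Proof of Theorem \ref{gaps} (a) and (b).}
Take $z$ in the event in (a), and increase each $z_{y_i}$ by an arbitrary element of $\{0,\ldots,M-1\}$. The result lies in $\cZ(h+t)$, where $t$ equals $M$ on the edges ending at some $y_i$ and vanishes elsewhere. The values $z_{x_i}$ are unchanged, so each result arises at most $\rho^r$ times. Since $|t|\leq2kMr$, Lemma \ref{relax} gives (a).

On the event in (b), at least half of the edges of $S$ have gap at most $2\varepsilon M$. Among them we can choose at least $|S|/(16k)$ edges without common endpoints. By (a), the probability is at most $2^{|S|}(C\varepsilon)^{|S|/(16k)}$. This proves (b) for small $\varepsilon$.
\qed

\medskip
For (c), and again in Section \ref{sec5}, we need to close a given gap by a local change. For a positive integer $K$, put
\[L=\lceil2(K+1)/\varepsilon\rceil,\qquad\delta=\lfloor\varepsilon M/100\rfloor.\]
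We call $z\in\cZ(h)$ \emph{$K$-regular} at $e=(x,y)$ if $\eta_e\leq KM$, and the gaps along every directed path of $L$ edges ending at $y$ have sum greater than $\varepsilon ML$. Paths have no repeated vertices. Let $A_e$ be the set of $z\in\cZ(h)$ such that $\eta_e<2\delta$, and every other edge incident with $x$ or $y$ has gap at least $9\delta$.

\begin{lem}\label{surgery}
Suppose that $g>2L+2$. There are a finite set $\Xi$ and a map $(z,\xi)\mapsto\tilde z\in A_e$, defined for $\xi\in\Xi$ and for $z$ that is $K$-regular at $e$, with the following properties. The map commutes with adding constants. We have $0\leq\tilde z-z\leq LM$, and $\tilde z=z$ at distance greater than $L$ from $y$. Every $\tilde z$ has at most $C_K|\Xi|$ preimages, where $C_K$ depends only on $K$, $k$ and $\kappa$.
\end{lem}

\pf
We identify the ball of radius $L+1$ around $y$ with a ball in $\ZZ^k$, and write $\|v\|=|v-y|_1$. Let $Q$ be the set of $v$ with $\|v\|\leq L$ from which a directed path of $\|v\|$ edges leads to $y$. Let $d(v)$ be the sum of $h$ along such a path. By homogeneity, it does not depend on the path. The sum of the gaps along the path is $\gamma(v)=d(v)+z_v-z_y\geq0$. Note that if $(v,v')\in E$, $v'\in Q$ and $\|v'\|<L$, then $v\in Q$.

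Let $\Xi=\{0,\ldots,\delta-1\}^Q$. Put $J(x)=\delta$, and $J(v)=10\delta\|v\|$ for $v\neq x$. For $v\in Q$, define
\[T_v=z_y-d(v)+KM+10\delta+J(v)+\xi_v.\]
Let $\tilde z=\max(z,T)$ on $Q$, and $\tilde z=z$ elsewhere. We have
\[T_v-z_v=KM+10\delta+J(v)+\xi_v-\gamma(v)\leq\varepsilon ML-\gamma(v).\]
So $\tilde z-z\leq LM$. By regularity, $T_v<z_v$ when $\|v\|=L$, and $T_v\geq z_v+10\delta$ for $v\in\{x,y\}$.

Consider the gaps of $T$ on the edges $(v,v')$ inside $Q$. If $\|v'\|<\|v\|$, the gap is $J(v)-J(v')+\xi_v-\xi_{v'}$. This lies in $(0,2\delta)$ for the edge $e$, and is at least $9\delta$ otherwise. If $\|v'\|>\|v\|$, then $d(v')>d(v)$, and the gap is at least $M-20\delta\geq9\delta$.

Now let $(v,v')$ be any edge. If $\tilde z_{v'}=z_{v'}$, then its gap in $\tilde z$ is at least $\tilde z_v-z_v$. Otherwise $\tilde z_{v'}=T_{v'}$ and $v\in Q$, so its gap in $\tilde z$ is at least its gap in $T$. Since $\tilde z=T\geq z+10\delta$ at $x$ and $y$, it follows that $\tilde z\in A_e$.

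To recover $(z,\xi)$ from $\tilde z$, choose the set $U\subseteq Q$ on which $\tilde z>z$, then the values of $z$ on $U$, and then the values of $\xi$ outside $U$. This determines $\xi$ on $U$. So the number of preimages is at most
\[\sum_{U\subseteq Q}(LM)^{|U|}\delta^{|Q|-|U|}=(LM+\delta)^{|Q|}\leq C_K|\Xi|.\]
This completes the proof.
\qed

\medskip
\noindent{\it Proof of Theorem \ref{gaps} (c).}
Let $e=(x,y)$ have type $s$. By Markov's inequality and (b), $z$ is $K$-regular at $e$ with probability at least $1/2$ for a suitable constant $K$. By Lemma \ref{surgery}, $\PP(A_e)\geq c$. If $z\in A_e$, then increasing $z_y$ by $2\delta$ violates the constraint at $e$ by at most $2\delta$, and violates no other constraint. Hence
\[N(h+2\delta\one_e)\geq(1+c)N(h).\]
Let $\one_s$ be the indicator of the edges of type $s$. Apply Lemma \ref{BM} to the $n$ vectors $h+2\delta\one_{e'}$ with $e'$ of type $s$, together with $2\delta$ copies of $h-\one_s$. We get $N(h)\geq\exp(cn/M)N(h-\one_s)$. The same argument applies to $h+\one_s$, which is homogeneous with $\kappa+1$ in place of $\kappa$. Thus
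\begin{equation}\label{pressure}
N(h+\one_s)\geq\exp(cn/M)N(h).
\end{equation}
Let $t(s)$ be the sum of $t$ over the edges of type $s$. Apply Lemma \ref{BM} to $h-t'$ for the $n$ translates $t'$ of $t$, together with $t(s)$ copies of $h+\one_s$ for each $s$. By \eqref{pressure},
\[\left(\frac{N(h-t)}{N(h)}\right)^n\leq\prod_{s\in D}\left(\frac{N(h)}{N(h+\one_s)}\right)^{t(s)}\leq\exp(-cn|t|/M).\]
Since $N(h-t)/N(h)$ is the probability in (c), the proof is complete.
\qed

\section{Proof of Theorem \ref{convex}}

In this section, we show that a small amount of Gaussian noise makes the law of $z$ log-concave, apart from a negligible error. Convexity produced by Gaussian smoothing is familiar from other spin systems, see for example \cite{BB}. The starting point is the identity
\begin{equation}\label{hess}
-\Hess\log f_\sigma(\varphi)=\sigma^{-2}I-\sigma^{-4}\Cov_\varphi(z),
\end{equation}
which holds in the same form for the convolution of any measure with a Gaussian. We shall prove that the off-diagonal entries of this matrix are nonpositive, and that its row sums are negligible on a large convex set.

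The first lemma is an instance of Sheffield's cluster swapping \cite{She}. Let $z$ and $z'$ be independent with law $\PP_\varphi$, and put $z^+=\max(z,z')$ and $z^-=\min(z,z')$. We call an edge $e=(x,y)$ \emph{linked} if $z_y^+-z_x^->h_e$. We write $x\leftrightarrow y$ if $x$ and $y$ are joined by linked edges, regardless of their directions.

\begin{lem}\label{swap}
For all $\sigma$, $\varphi$ and $x\neq y$, we have
\[\Cov_\varphi(z_x,z_y)=\tfrac12\,\EE\big[\,|z_x-z_x'|\,|z_y-z_y'|\,;\,x\leftrightarrow y\,\big]\geq0.\]
The same holds if $\PP_\varphi$ is conditioned on the values at some of the vertices.
\end{lem}

\pf
Both $z^+$ and $z^-$ are height functions. Given these two functions, the pair $(z,z')$ is specified by the signs of $z-z'$ at the vertices where $z^+\neq z^-$. All admissible choices of signs have the same weight. An edge that is not linked imposes no condition on the signs. At the endpoints of a linked edge we have $z^+\neq z^-$, and the condition is that the two signs agree. So the signs are constant on the components of the linked edges, and are otherwise independent and uniform. The formula follows, since the covariance is $\frac12\EE[(z_x-z_x')(z_y-z_y')]$.
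\qed

\medskip
Put
\[\tau=M^{1/4},\qquad\ell=\lceil\tau\rceil,\qquad\rho_0=\tau^{3/2},\qquad\rho=\tau^{7/2}.\]
Let $\Omega$ be the set of $\varphi\in\RR^V$ such that $\eta_e(\varphi)\geq-\rho_0$ for all $e$, and $\sum_{e\in S}\eta_e(\varphi)>\rho\ell$ for every $S\subseteq E$ that forms a tree with $\ell$ edges when directions are ignored. The set $\Omega$ is convex and is invariant under adding constants. Since the sum of all the gaps is fixed, we have $|\Pi\varphi|\leq(nM)^C$ on $\Omega$.

\begin{lem}\label{rows}
The row sums of $\Hess\log f_\tau(\varphi)$ are negligible, uniformly for $\varphi\in\Omega$.
\end{lem}

\pf
In this proof, $\PP_\varphi$ refers to $\sigma=\tau$. Call an edge short if $\eta_e(\varphi)\leq\rho$. By the definition of $\Omega$, every component $W$ of the graph of short edges has at most $\ell$ vertices. Let $\PP'$ be defined like $\PP_\varphi$, but with the constraints imposed only on the short edges. Under $\PP'$, the components are independent.

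For $y\in W$, let $z_y^*$ be the minimum of $\lfloor\varphi_x\rfloor+\sum_{e\in p}h_e$ over all $x\in W$ and all directed paths $p$ of short edges from $x$ to $y$, the empty path included. Since $h>0$, the function $z^*$ satisfies the constraints on the short edges. We have $\sum_{e\in p}h_e\geq\varphi_y-\varphi_x-\ell\rho_0$, so $|z_y^*-\varphi_y|\leq1+\ell\rho_0$. Bounding the normalizing constant from below by the weight of $z^*$, we get for $r\geq\rho/2$ that
\begin{equation}\label{tail}
\PP'\big(|(z-\varphi)|_W|\geq r\big)\leq(C\tau)^\ell\exp\left(\frac{\ell(1+\ell\rho_0)^2}{2\tau^2}-\frac{r^2}{4\tau^2}\right)\leq\exp\left(-\frac{r^2}{8\tau^2}\right).
\end{equation}
If $|z-\varphi|_\infty\leq\rho/2$, then the constraints on the other edges hold automatically. So $\PP_\varphi$ is $\PP'$ conditioned on an event whose complement has negligible probability. By \eqref{tail}, the fourth moment of $|z-\varphi|$ under $\PP'$ is at most $(nM)^C$. Hence the covariance matrices of the two laws differ by a negligible amount.

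Under $\PP'$, write $z|_W=\zeta+\bar z\one$, where $\zeta$ has sum zero. Let $\bar\varphi$ be the mean of $\varphi$ on $W$. Given $\zeta$, the variable $\bar z$ ranges over a coset of $\ZZ$, with weights $\exp(-|W|(\bar z-\bar\varphi)^2/2\tau^2)$. Since $\tau^2/|W|\geq\tau/2$, Poisson summation shows that its conditional mean and variance differ negligibly from $\bar\varphi$ and $\tau^2/|W|$, uniformly in $\zeta$. Therefore, for $x\in W$,
\[\sum_{y\in V}\Cov'(z_x,z_y)=|W|\big(\Var'(\bar z)+\Cov'(\zeta_x,\bar z)\big)\]
differs negligibly from $\tau^2$. The lemma now follows from \eqref{hess}.
\qed

\medskip
\noindent{\it Proof of Theorem \ref{convex}.}
Let $X=z+\tau\cN_1$ and $Y=X+\sigma_1\cN_2$, where $\sigma_1^2=\sigma^2-\tau^2$ and $\cN_1,\cN_2$ are independent standard Gaussian vectors.

We first note that $\PP(X\notin\Omega)$ is negligible. Indeed, there are at most $n(4k)^{2\ell}$ trees with $\ell$ edges. By Theorem \ref{gaps} (b), outside an event of negligible probability, the gaps of $z$ on each of them have sum greater than $\varepsilon M\ell$. We also have $|\tau\cN_1|_\infty\leq\rho_0/2$ outside such an event. Since $\varepsilon M>\rho+\rho_0$, these two conditions imply that $X\in\Omega$.

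Let $\vartheta$ be a negligible bound for the absolute values of the row sums in Lemma \ref{rows}. By \eqref{hess} and Lemma \ref{swap}, the matrix $-\Hess\log f_\tau$ is the sum of a positive semidefinite Laplacian and the diagonal matrix of its row sums. So it is at least $-\vartheta I$ on $\Omega$. It follows that
\[\tilde f(\varphi)=\one_\Omega(\varphi)\,f_\tau(\Pi\varphi)\exp\big(-\vartheta|\Pi\varphi|^2/2\big)\]
is log-concave and invariant under adding constants.

For $\varphi\in\Omega$, the function $t\mapsto\log f_\tau(\varphi+t\one)$ has period $1$, and its second derivative is at most $n\vartheta$ in absolute value. So its oscillation is negligible. Hence $\tilde f/f_\tau-1$ is negligible on $\Omega$. Let $\tilde X$ have density proportional to $\tilde f$ on $\RR^V/\ZZ\one$, and put $\tilde Y=\tilde X+\sigma_1\cN_2$. Then the total variation distance between $(X,Y)$ and $(\tilde X,\tilde Y)$ is at most a negligible number $\nu_0$.

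By Pr\'ekopa's theorem \cite{Pre}, the density of $\tilde Y$ is $\exp(-\Phi_0)$ with $\Phi_0$ convex. The function $\Phi_0$ is smooth and invariant under adding constants. As in \eqref{hess},
\begin{align*}
\Hess\Phi_0(\varphi)&=\sigma_1^{-2}I-\sigma_1^{-4}\Cov(\tilde X-\tilde Y\mid\tilde Y=\varphi),\\
-\Hess\log f_\sigma(\varphi)&=\sigma_1^{-2}I-\sigma_1^{-4}\Cov(X-Y\mid Y=\varphi).
\end{align*}
In particular, $0\leq\Hess\Phi_0\leq\sigma_1^{-2}I$.

Both $\tilde X-\tilde Y$ and $X-Y$ have the law of $\sigma_1\cN_2$. By Markov's inequality, outside a set of $\varphi$ of probability $O(\nu_0^{1/4})$, the two conditional laws above are within total variation distance $\nu_0^{3/4}$, and have fourth moments at most $\nu_0^{-1/4}(nM)^C$. By the Cauchy--Schwarz inequality, their covariance matrices then differ by a negligible amount. In view of \eqref{hess}, the off-diagonal entries of $\Hess\Phi_0(\varphi)$ differ negligibly from those of $\cL(\varphi)$. Both matrices have row sums zero. So their difference has norm at most a negligible number $\nu$.

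Finally, let $\Phi=\Phi_0+\nu|\Pi\varphi|^2/2$ plus a normalizing constant. Then (b) and (c) hold. Since $|\Pi\tilde X|\leq(nM)^C$, the added term changes the law of $\Pi\tilde Y$ negligibly, and (a) holds as well.
\qed

\section{Proof of Theorem \ref{var}}\label{sec5}

In this section, we compare the network with conductances $\omega_{xy}(Y)$ with the graph $G$. We take $\sigma=\varepsilon_1M$, where the constant $\varepsilon_1\in(0,1)$ satisfies
\begin{equation}\label{eps1}
9\exp(-\varepsilon/4\varepsilon_1)\leq(100k)^{-2}.
\end{equation}
Let $K$ be a large constant, to be fixed in Lemma \ref{perc}, and let $L$ and $\delta$ be as in Lemma \ref{surgery}. We identify the edges of $G$ with the directed edges of types $\be_1,\ldots,\be_k$. Such an edge $e=(x,y)$ is called \emph{open} if $z$ is $K$-regular at $e$, and $|z_v-Y_v|\leq KM$ for all $v$ within distance $L$ of $y$.

\begin{lem}\label{cond}
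For every edge $e=(x,y)$ of $G$, we have $\omega_{xy}(Y)\geq c_KM^{-2}\,\PP(e\text{ is open}\mid Y)$, where $c_K>0$ depends only on $K$, $k$ and $\kappa$.
\end{lem}

\pf
Fix $Y=\varphi$. Let $A_e'$ be the set of $z\in A_e$ with $|z_v-\varphi_v|\leq(K+L)M$ for $v\in\{x,y\}$. If $e$ is open for $z$, then Lemma \ref{surgery} produces $\tilde z\in A_e'$. We have $\PP_\varphi(\tilde z)\geq c_K\PP_\varphi(z)$, since $\sigma=\varepsilon_1M$. The bound on the number of preimages gives
\[\PP_\varphi(A_e')\geq c_K\,\PP_\varphi(e\text{ is open}).\]

Let $\mathcal F$ be generated by the values of $z$ outside $\{x,y\}$. The law $\PP_\varphi$ is a product measure restricted to a sublattice of $\ZZ^V$. By Holley's inequality \cite{Hol}, the conditional expectations of $z_x$ and $z_y$ given $\mathcal F$ are increasing functions of $z$. By the FKG inequality \cite{FKG}, their covariance is nonnegative. Therefore
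\[\Cov_\varphi(z_x,z_y)\geq\EE_\varphi\big[\Cov_\varphi(z_x,z_y\mid\mathcal F)\big].\]
The conditional covariance is nonnegative by Lemma \ref{swap}. It remains to show that it is at least $c_KM^2$ when the values outside $\{x,y\}$ are those of some $z\in A_e'$.

Consider the changes of $(z_x,z_y)$ by the integer vectors in the two squares
\[[2\delta,3\delta)\times[\delta,2\delta)\qquad\text{and}\qquad[-2\delta,-\delta)\times[-3\delta,-2\delta).\]
All of them give height functions, because the gap at $e$ increases and the other gaps at $x$ and $y$ were at least $9\delta$. The normalizing constant of the conditional law is at most $C\sigma^2$, and each of these points has weight at least $c_K$. So each square has conditional probability at least $c_K$. If two samples fall into the first and the second square, respectively, then they differ by at least $3\delta$ at both $x$ and $y$. The edge $e$ is then linked, since $\eta_e(z)<2\delta$. Lemma \ref{swap} gives the required bound.
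\qed

\medskip
We next show that the open edges conduct almost as well as $G$. The detours in the proof follow Antal and Pisztora \cite{AP}. Two points of $\ZZ^k$ are $*$-adjacent if they are at distance $1$ in $|\cdot|_\infty$. For a finite $*$-connected set $W\subseteq\ZZ^k$, the exterior of $W$ is the infinite component of $\ZZ^k\setminus W$ in the usual lattice graph. We use the following theorem of Kesten \cite{Kes}, see also \cite{Tim}: for $k\geq2$, the exterior vertices that are $*$-adjacent to $W$ form a connected subgraph of the usual lattice graph.

\begin{lem}\label{perc}
There is a constant $K$ such that, for all $x\neq y$, with probability at least $1/2$ the effective resistance between $x$ and $y$ in the graph of open edges is at most $CR(x,y)$.
\end{lem}

\pf
Call a vertex bad if some edge of $G$ incident with it is not open, and good otherwise. A bad vertex has one of three witnesses within distance $L+1$:
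\begin{itemize}
\item[(i)] an incident edge with gap greater than $KM$;
\item[(ii)] a directed path of $L$ edges, ending at the vertex or at a neighbor, with total gap at most $\varepsilon ML$;
\item[(iii)] a vertex $v$ with $|z_v-Y_v|>KM$.
\end{itemize}
Suppose that $r$ vertices at pairwise distances at least $3L$ are bad. Their witnesses are disjoint, and at least $r/3$ of them are of the same kind. We sum over the possible witnesses. For kind (i) we use Theorem \ref{gaps} (c). For kind (ii) we apply Theorem \ref{gaps} (b) to the union of the paths. For kind (iii) we use the independence of the noise. Since $L$ is comparable to $K$, the probability that all $r$ vertices are bad is at most $(C\exp(-cK))^r$, with $c$ and $C$ independent of $K$.

Lift the bad vertices to $\ZZ^k$, and call their $*$-connected components clusters. For a bad vertex $v$, let $\rad(v)$ be the supremum of the distances from $v$ to the vertices of its cluster. For a good vertex, put $\rad(v)=-1$.

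Suppose that $\rad(v)\geq s$, where $0\leq s\leq g/3$. Take a $*$-path of bad vertices from $v$, stopped when it reaches distance $s$. Put $v_0=v$, and for $1\leq i\leq s/3L$, let $v_i$ be the last vertex of the path at distance $3L$ from $v_{i-1}$. These vertices are at pairwise distances at least $3L$, and so are their images in $V$. Counting the possible sequences, we get
\begin{equation}\label{radius}
\PP(\rad(v)\geq s)\leq\theta^{1+\lfloor s/3L\rfloor},\qquad\text{where }\theta=C(6L+1)^k\exp(-cK).
\end{equation}
Fix $K$ so large that $\sum_{s\geq0}(2s+1)^k\theta^{1+\lfloor s/3L\rfloor}\leq1/10$.

Let $\mathcal E$ be the event that all radii are less than $\lfloor g/3\rfloor$. By \eqref{radius}, it has probability at least $9/10$, since $g\geq C_2\log n$. On $\mathcal E$, if a point is not exterior to some cluster, then it lies within distance $\rad(v)$ of a vertex $v$ of that cluster. This is seen by moving from the point in the two directions $\pm\be_1$. Hence, with probability at least $7/10$, the event $\mathcal E$ holds and all lifts of $x$ and $y$ are exterior to all clusters. Assume that this is the case.

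Let $I$ be the unit current flow from $x$ to $y$ in $G$, so that $\sum I_e^2=R(x,y)$. This flow is the average of a random path that uses each edge $e$ with probability $|I_e|$. Lift this path to $\ZZ^k$. Let $W$ be the first cluster that it meets. The vertex before its first visit to $W$ and the vertex after its last visit to $W$ are exterior to $W$. By Kesten's theorem, they can be joined by a path through vertices outside $W$ that are $*$-adjacent to $W$. Such vertices are good. Insert this detour, and continue in the same way along the rest of the path. We obtain a walk from $x$ to $y$ along open edges.

Charge each detour to the edge by which the original path entered the cluster. On $\mathcal E$, a detour projects injectively to $V$. Let $r_e$ be one plus the larger radius of the endpoints of $e$. Averaging the new walks gives a unit flow $I'$ on the open edges, with
\[|I'_{e'}|\leq\sum_e|I_e|\,\one\{\mathrm{dist}(e,e')\leq r_e\}.\]
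By Minkowski's inequality, \eqref{radius} and Young's inequality, the expected energy of $I'$ on our event is at most
\[\sum_{e'}\Big(\sum_e|I_e|\,C\exp(-c\,\mathrm{dist}(e,e'))\Big)^2\leq C\sum_eI_e^2=CR(x,y).\]
Markov's inequality and Thomson's principle complete the proof.
\qed

\medskip
For a positive semidefinite matrix $H$ with $H\one=0$, and for fixed $x\neq y$, put
\[\cC(H)=\inf\{\langle v,Hv\rangle: v_x-v_y=1\}.\]
This is increasing and concave in $H$. For the Laplacian of a network, it is the reciprocal of the effective resistance. The next lemma is a form of the quantile Brascamp--Lieb inequality of Magazinov and Peled \cite{MaP}. We include a short proof.

\begin{lem}\label{quantile}
Let $\varphi$ have the density $\exp(-\Phi)$ of Theorem \ref{convex}. If $\cC(\Hess\Phi(\varphi))\geq A$ with probability at least $1/4$, then $\Var(\varphi_x-\varphi_y)\leq C/A$.
\end{lem}

\pf
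Let $\exp(-\psi)$ be the density of $S=\varphi_x-\varphi_y$, and let $p$ be its maximum. By the theorem of Brascamp and Lieb on marginals \cite[Theorem 4.2]{BL},
\[\psi''(s)\geq\EE\big[\cC(\Hess\Phi(\varphi))\mid S=s\big].\]
So $\psi$ is convex, and $\psi''(S)\geq A/8$ with probability at least $1/8$.

Choose $s_-<s_+$ with $\PP(S\leq s_-)=\PP(S\geq s_+)=1/32$. If $\psi'(s_+)>0$, then convexity gives $\PP(S\geq s_+)\leq p/\psi'(s_+)$. Thus $\psi'(s_+)\leq32p$, and similarly $\psi'(s_-)\geq-32p$. The part of $[s_-,s_+]$ on which $\psi''\geq A/8$ has probability at least $1/16$, so it has length at least $1/(16p)$. Integrating $\psi''$, we get $A/(128p)\leq64p$. A log-concave density with maximum $p$ has variance at most $C/p^2$, and the lemma follows.
\qed

\medskip
\noindent{\it Proof of Theorem \ref{var}.}
Fix $x\neq y$ and write $R=R(x,y)$. Let $\varphi$ have the density $\exp(-\Phi)$. By Theorem \ref{convex} (a), the difference between $\Var(\varphi_x-\varphi_y)$ and
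\begin{equation}\label{noise}
\Var(Y_x-Y_y)=\Var(z_x-z_y)+2\sigma^2
\end{equation}
is negligible.

We first prove the upper bound. Let $\cL_0$ be the Laplacian of the graph of open edges. By Lemmas \ref{swap} and \ref{cond}, we have $\cL(Y)\geq cM^{-2}\EE[\cL_0\mid Y]$. By concavity,
\[\cC(\cL(Y))\geq cM^{-2}\,\EE[\cC(\cL_0)\mid Y].\]
By Lemma \ref{perc}, we have $\cC(\cL_0)\geq c/R$ with probability at least $1/2$. So, with probability at least $1/3$, the conditional probability of this event given $Y$ is at least $1/4$. In that case $\cC(\cL(Y))\geq c/(M^2R)$. By Theorem \ref{convex} (a) and (c), Lemma \ref{quantile} applies with $A=c/(M^2R)$. Together with \eqref{noise}, this gives $\Var(z_x-z_y)\leq CM^2R$.

For the lower bound, we claim that for all $u\neq u'$ at graph distance $d$ in $G$,
\begin{equation}\label{decay}
\EE\,\omega_{uu'}(Y)\leq CM^{-2}\exp(-d).
\end{equation}
Given $Y$, let $z'$ be an independent sample from $\PP_Y$. Then $Y-z$ and $Y-z'$ both have the law of $\sigma\cN$. By Lemma \ref{swap} and the Cauchy--Schwarz inequality, the left side of \eqref{decay} is at most $C\sigma^{-2}\PP(u\leftrightarrow u')^{1/2}$.

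If $u\leftrightarrow u'$, then one of at most $(4k)^d$ paths with $d$ edges starting at $u$ consists of linked edges. The gap of $z$ at a linked edge is less than the sum of the values of $|z-z'|$ at its endpoints. So either the gaps of $z$ on this path have sum at most $\varepsilon Md$, or one of the sums $\sum|Y_v-z_v|$ and $\sum|Y_v-z_v'|$ over its vertices exceeds $\varepsilon Md/4$. Each of these three events has probability at most $(100k)^{-2d}$. For the first one, this is Theorem \ref{gaps} (b). For the other two, it follows from $\EE\exp|\cN_v|<3$ and \eqref{eps1}. This proves \eqref{decay}.

Let $v$ be the voltage on $G$ with $v_x=1$ and $v_y=0$. It takes values in $[0,1]$ and has Dirichlet energy $1/R$. For $i\in\ZZ^k$, we have $\sum_u(v_{u+i}-v_u)^2\leq|i|_1^2/R$. So \eqref{decay} gives $\EE\langle v,\cL(Y)v\rangle\leq C/(M^2R)$. By Theorem \ref{convex} and $R\leq n$, the same bound holds for $\EE\langle v,\Hess\Phi(\varphi)v\rangle$. Put $S=\varphi_x-\varphi_y$. Integration by parts yields
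\[1=\big(\EE[(S-\EE S)\,\partial_v\Phi]\big)^2\leq\Var(S)\,\EE[(\partial_v\Phi)^2]=\Var(S)\,\EE\langle v,\Hess\Phi(\varphi)v\rangle.\]
By \eqref{noise}, we obtain $\Var(z_x-z_y)\geq cM^2R-2M^2$. On the other hand, Theorem \ref{gaps} (a) with $r=1$ gives $\Var(z_x-z_y)\geq cM^2$. These two bounds together give $\Var(z_x-z_y)\geq cM^2R$. This completes the proof.
\qed

\medskip
Two questions are not settled here. We have not identified the constant in the average size. We have also not treated the case in which the $b_j$ have the same order as $a$. The factor $(\log a)^4$ is used in Section 4 to make the effect of the lattice $\ZZ^V$ negligible, and that argument does not apply when $B/a$ is bounded.

\end{document}
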